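\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\veps}{\varepsilon}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\UU{\mathbb U}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Sums of powers of complex polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shapiro's conjecture that every binary form of degree $kd$ is a sum of $k$ $k$-th powers of forms of degree $d$. We also show that $k^n+n+1$ powers suffice for all forms in $n+1$ variables, and that $(1/2+o(1))k$ powers suffice for all polynomials if the degrees of the summands are unrestricted.
\end{abstract}

\maketitle

\section{Introduction}

Every complex polynomial is a sum of $k$-th powers of polynomials, and Waring's problem asks how many powers are needed. Throughout the paper, $k\geq 2$ is an integer. For $n,d\geq 1$, we denote by $r_k(n,d)$ the least integer $r$ such that every $F\in\CC[x_1,\dots,x_n]$ of degree at most $kd$ can be written
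$$F=u_1^k+\cdots+u_r^k,\qquad \deg(u_i)\leq d.$$
After homogenization, this is the \emph{maximal $k$-rank} of forms of degree $kd$ in $n+1$ variables. Since complex numbers have $k$-th roots, linear combinations of powers may be used in place of sums. Counting parameters gives
\begin{equation}\label{eq:count}
r_k(n,d)\geq \binom{kd+n}{n}\Big/\binom{d+n}{n}.
\end{equation}

For a \emph{general} polynomial, the number of powers is found by computing the rank of a differential. This gives no direct information on special polynomials, which may need more summands. Our concern is with bounds valid for \emph{all} polynomials, and we obtain them in three settings.

\subsection{Binary forms}

A general binary form of degree $kd$ needs exactly $\lceil (kd+1)/(d+1)\rceil$ powers (see \cite{LORS}). B.~Shapiro conjectured that $k$ powers always suffice. The conjecture is stated by Lundqvist, Oneto, Reznick and Shapiro in \cite{LORS}, and again in the problem list \cite{FLOS}. It is classical for $k=2$ and for $d=1$, and the case $(k,d)=(3,2)$ is proved in \cite{LORS}: a binary sextic is a sum of three cubes. For arbitrary $k$ and $d$, the best earlier estimates known to us come from the theorem of Blekherman and Teitler \cite{BT} that the maximal rank is at most twice the generic one. For large $d$ they give about $2k$ powers.

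Our main result is that the conjectured bound holds.

\begin{theorem}\label{thm:binary}
Every complex binary form of degree $kd$ is a sum of at most $k$ $k$-th powers of forms of degree $d$.
\end{theorem}

The bound is optimal: together with \eqref{eq:count}, it gives $r_k(1,d)=k$ for all $d\geq k-1$.

\subsection{Forms in several variables}

Fr\"oberg, Ottaviani and Shapiro proved in \cite{FOS} that a general form of degree $kd$ in $n+1$ variables is a sum of $k^n$ $k$-th powers. By \eqref{eq:count}, no smaller number works when $d$ is large. Combined with \cite{BT}, this yields $r_k(n,d)\leq 2k^n$. We show that the passage from general forms to all forms costs at most $n+1$ summands.

\begin{theorem}\label{thm:several}
For all $n,d\geq1$, one has $r_k(n,d)\leq k^n+n+1$. In particular, once $d$ is large enough in terms of $n$ and $k$,
$$k^n\leq r_k(n,d)\leq k^n+n+1.$$
\end{theorem}

We do not know whether the term $n+1$ can be removed when $n\geq 2$.

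\subsection{Summands of arbitrary degree}

Let $W(k)$ be the least number of $k$-th powers in $\CC[x]$ whose sum is $x$. By substitution, every element of a unital complex algebra, for instance every polynomial or every entire function, is a sum of $W(k)$ $k$-th powers. The problem of finding this number goes back to Heilbronn \cite[Problem 2.26]{HL}. The identity
$$k^2x=\sum_{\omega^k=1}\omega^{-1}(1+\omega x)^k$$
shows that $W(k)\leq k$, and Newman and Slater \cite{NS} proved that $W(k)\geq\sqrt k$. The constant $1$ has nontrivial representations with $O(\sqrt k)$ terms (see \cite{NS,GH}), but for $x$ we know of no earlier improvement on the bound $k$.

In fact, the conjecture in \cite{LORS,FLOS} comes with a second assertion: the binary form $xy^{kd-1}$ should need $k$ summands for every $d$. This amounts to the equality $W(k)=k$, and it turns out to be false.

\begin{theorem}\label{thm:free}
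For every $\veps>0$,
$$W(k)\leq \frac k2+O_\veps\big(k^{3/4+\veps}\big).$$
\end{theorem}

As a numerical instance, we shall see that $W(99)\leq 93$. The true order of $W(k)$ remains undetermined, and we do not compute $r_k(1,d)$ in the range $2\leq d\leq k-2$.

\subsection{Plan of the paper and method of proof}

Our starting point is the way Bayart \cite{Bay} constructs algebras of hypercyclic vectors. To control a power of a vector, he takes a linear combination of eigenvectors whose coefficients are roots of suitably rescaled data. In the limit the mixed terms of the power disappear, and a diagonal system is left. The mixed terms are removed in two ways in \cite{Bay}.

In \cite[Section 4]{Bay} the eigenvectors are geometric sequences, whose generating functions are simple fractions, and only the diagonal terms produce poles of the highest order. In Section \ref{sec:poles} a similar effect appears in the proof of Theorem \ref{thm:binary}. In \cite[Section 2]{Bay} the eigenvectors multiply like monomials, and the mixed terms are small because of a strictly convex weight. This leads to Theorem \ref{thm:several} in Section \ref{sec:convex}. Convex weights also have a long history in algebraic geometry, notably in Viro's patchworking and in Draisma's tropical bounds for generic ranks \cite{Dr}. Theorem \ref{thm:free} is proved in Section \ref{sec:truncated} by a separate argument.

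In linear dynamics an approximate solution is enough, whereas we need an exact identity. We therefore arrange for the limit system to have an \emph{isolated} solution, and then apply the following classical form of Rouch\'e's theorem.

\begin{lemma}\label{lem:rouche}
Let $\Psi$ and $\Psi_\veps$, $\veps>0$, be holomorphic maps from $\CC^M$ to $\CC^M$ such that $\Psi_\veps\to\Psi$ locally uniformly as $\veps\to0$. If $\Psi$ has an isolated zero, then $\Psi_\veps$ has a zero for all small $\veps>0$.
\end{lemma}

Indeed, on a small ball around an isolated zero, a holomorphic map has positive topological degree \cite[Appendix B]{Mil}. The map $\Psi_\veps$ has the same degree as soon as $\|\Psi_\veps-\Psi\|<\|\Psi\|$ on the boundary.

\section{Simple poles}\label{sec:poles}

\subsection{A general result for rational functions}

Theorem \ref{thm:binary} is a consequence of a statement on partial fractions.

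\begin{theorem}\label{thm:rational}
Let $R\in\CC(x)$ be nonzero. Assume that
\begin{enumerate}
\item $R$ vanishes at infinity;
\item every pole of $R$ has order at most $k-1$.
\end{enumerate}
Let $x_1,\dots,x_d$ be the distinct poles of $R$. Then $R$ is a sum of $k$ $k$-th powers of elements of
$$\operatorname{span}\left(1,\frac1{x-x_1},\dots,\frac1{x-x_d}\right).$$
\end{theorem}

We fix the weights $w_1=\cdots=w_{k-1}=1$ and $w_k=1-k$, whose sum is zero. For $\eta\in\CC^k$ and $l\geq1$, we set
$$p_l(\eta)=\sum_{i=1}^k w_i\eta_i^l.$$
Each pole will contribute one copy of the following system, which is solved in Subsection \ref{sub:local}.

\begin{lemma}\label{lem:local}
Let $a\in\{1,\dots,k-1\}$ and $b\in\CC\setminus\{0\}$. The set of $\eta\in\CC^k$ such that
$$p_a(\eta)=b,\qquad p_l(\eta)=0\ \text{ for all }l\in\{1,\dots,k\}\setminus\{a\},$$
is finite and nonempty.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
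Let $a_j\in\{1,\dots,k-1\}$ be the order of the pole $x_j$. Since $R$ vanishes at infinity,
$$R=\sum_{j=1}^d\sum_{l=1}^k\frac{b_{j,l}}{(x-x_j)^l},$$
where $b_{j,a_j}\neq0$ and $b_{j,l}=0$ for $l>a_j$. For $\veps>0$, put $\delta_j=\veps^{1/a_j}$. Our unknown is a matrix $\eta=(\eta_{i,j})\in\CC^{k\times d}$, whose columns we denote by $\eta^{(1)},\dots,\eta^{(d)}$. Define
$$v_i=1+\sum_{j=1}^d\frac{\delta_j\eta_{i,j}}{x-x_j}\quad(1\leq i\leq k),\qquad S=\sum_{i=1}^k w_iv_i^k.$$
It is enough to find $\veps>0$ and $\eta$ such that $S=\veps R$.

The value of $S$ at infinity is $\sum_i w_i=0$, so that
$$S=\sum_{j=1}^d\sum_{l=1}^k\frac{s_{j,l}(\eta,\veps)}{(x-x_j)^l},$$
where each $s_{j,l}$ is a polynomial in $\eta$. Hence $S=\veps R$ exactly when $\eta$ is a zero of the map $\Psi_\veps:\CC^{kd}\to\CC^{kd}$ with coordinates
$$\Psi_{\veps,j,l}(\eta)=\delta_j^{-l}\big(s_{j,l}(\eta,\veps)-\veps b_{j,l}\big),\qquad 1\leq j\leq d,\ 1\leq l\leq k.$$

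We compute the limit of $\Psi_\veps$ as $\veps\to0$, with $\eta$ in a bounded set. Fix $j$ and write
$$v_i=\frac{\delta_j\eta_{i,j}}{x-x_j}+g_{i,j}(x).$$
On a fixed small disc around $x_j$, the function $g_{i,j}$ is holomorphic and tends to $1$, uniformly in $x$ and $\eta$. By the binomial formula,
\begin{equation}\label{eq:principal}
\delta_j^{-l}s_{j,l}(\eta,\veps)=\sum_{i=1}^k w_i\sum_{r=l}^k\binom kr\delta_j^{r-l}\eta_{i,j}^r\,\frac{\big(g_{i,j}^{k-r}\big)^{(r-l)}(x_j)}{(r-l)!}.
\end{equation}
The derivatives in \eqref{eq:principal} are bounded by the Cauchy estimates, so the terms with $r>l$ tend to zero. The sum of the terms with $r=l$ tends to $\binom kl p_l(\eta^{(j)})$. On the other hand,
$$\delta_j^{-l}\veps b_{j,l}=\delta_j^{a_j-l}b_{j,l}$$
tends to zero if $l<a_j$, equals $b_{j,a_j}$ if $l=a_j$, and vanishes if $l>a_j$. Thus $\Psi_\veps$ converges locally uniformly to the map $\Psi$ given by
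$$\Psi_{j,l}(\eta)=\begin{cases}
\binom kl p_l(\eta^{(j)})-b_{j,a_j}&\text{if }l=a_j,\\[2pt]
\binom kl p_l(\eta^{(j)})&\text{if }l\neq a_j.
\end{cases}$$
The columns of $\eta$ no longer interact. By Lemma \ref{lem:local}, the zero set of $\Psi$ is a product of $d$ finite nonempty sets. Lemma \ref{lem:rouche} now provides a zero of $\Psi_\veps$ for small $\veps>0$.
\end{proof}

\subsection{Application to binary forms}

\begin{proof}[Proof of Theorem \ref{thm:binary}]
We argue by induction on $d$, the case $d=0$ being clear. Let $F$ be a nonzero binary form of degree $kd$, with $d\geq 1$. If $F=\ell^kG$ for some linear form $\ell$, we decompose $G$ by the induction hypothesis and multiply each summand by $\ell^k$.

Otherwise, all the zeros of $F$ on the projective line have multiplicity at most $k-1$. As $(k-1)d<kd$, there are at least $d+1$ distinct zeros. After a linear change of variables, one of them is at infinity. Then $f(x)=F(x,1)$ has degree less than $kd$, and we may select $d$ distinct roots $x_1,\dots,x_d$ of $f$. Their multiplicities $m_1,\dots,m_d$ belong to $\{1,\dots,k-1\}$.

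Set $A=\prod_{j=1}^d(x-x_j)$ and $R=f/A^k$. The function $R$ vanishes at infinity, and its poles are the points $x_j$, with orders $k-m_j\in\{1,\dots,k-1\}$. Theorem \ref{thm:rational} gives $R=\sum_{i=1}^k v_i^k$, where each $Av_i$ is a polynomial of degree at most $d$. Therefore $f=\sum_{i=1}^k(Av_i)^k$, and it remains to homogenize.
\end{proof}

\subsection{Proof of Lemma \ref{lem:local}}\label{sub:local}

Put $y=\eta_k$. The system says that, for $1\leq l\leq k$, the power sum $\eta_1^l+\cdots+\eta_{k-1}^l$ equals $(k-1)y^l$ if $l\neq a$, and $(k-1)y^a+b$ if $l=a$. In view of the expansion $\log(1-\eta z)=-\sum_{l\geq1}\eta^lz^l/l$, this is equivalent to the congruence of power series
\begin{equation}\label{eq:congruence}
\prod_{i=1}^{k-1}(1-\eta_iz)\equiv(1-yz)^{k-1}\exp\left(-\frac{bz^a}a\right)\pmod{z^{k+1}}.
\end{equation}
The products on the left are precisely the polynomials of degree at most $k-1$ with constant term $1$. Such a polynomial determines $\eta_1,\dots,\eta_{k-1}$ up to order. Consequently, for a given $y$, the congruence \eqref{eq:congruence} has at most $(k-1)!$ solutions, and it has one if and only if the coefficient of $z^k$ on the right vanishes. That coefficient is
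$$h(y)=\sum_{1\leq q\leq k/a}\frac1{q!}\left(-\frac ba\right)^q\binom{k-1}{k-qa}(-y)^{k-qa}.$$
The term $q=1$ shows that $h$ has degree exactly $k-a\geq1$. So $h$ has at least one root, and only finitely many. \qed

\begin{remark}
For $a=k$, the polynomial $h$ is a nonzero constant and the system has no solution. This is why the poles have to be placed at roots of $f$.
\end{remark}

\section{Convex weights}\label{sec:convex}

\subsection{A general result for Laurent polynomials}

For $a=(a_1,\dots,a_n)\in\RR^n$, we use the convention $a_0=0$. A nonempty compact polytope $P\subset\RR^n$ is called \emph{alcoved} if it is defined by inequalities of the form $a_i-a_j\leq m$, with $0\leq i,j\leq n$ and $m\in\ZZ$. We write $\mathcal L(P)$ for the span of the monomials $z^a=z_1^{a_1}\cdots z_n^{a_n}$, $a\in P\cap\ZZ^n$.

\begin{theorem}\label{thm:alcoved}
Let $P\subset\RR^n$ be an alcoved polytope. Every element of $\mathcal L(kP)$ is a sum of $k^n+n+1$ $k$-th powers of elements of $\mathcal L(P)$.
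\end{theorem}

The weight we use is the strictly convex function
$$\nu(a)=\sum_{0\leq i<j\leq n}(a_i-a_j)^2.$$
For $\gamma\in\ZZ^n$ and $0\leq r\leq k-1$, define $\sigma_r(\gamma)\in\ZZ^n$ by
$$\sigma_r(\gamma)_i=\left\lfloor\frac{\gamma_i+r}k\right\rfloor.$$
This formula is also valid for $i=0$. The vectors $\sigma_r(\gamma)$ add up to $\gamma$, and they increase coordinatewise from $\sigma_0(\gamma)=\lfloor\gamma/k\rfloor$ to $\sigma_{k-1}(\gamma)=\lceil\gamma/k\rceil$. The next lemma singles out the dominant term in each coefficient of a $k$-th power. It is a form of the well-known sorting of monomials (compare \cite[Chapter 14]{St}).

\begin{lemma}\label{lem:sorting}
Let $\gamma\in\ZZ^n$.
\begin{enumerate}
\item Among the decompositions $\gamma=a^{(0)}+\cdots+a^{(k-1)}$ in $\ZZ^n$, the sum $\sum_r\nu(a^{(r)})$ is minimal exactly for the rearrangements of $(\sigma_r(\gamma))_r$.
\item If $P$ is alcoved and $\gamma\in kP$, then $\sigma_r(\gamma)\in P$ for all $r$.
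\end{enumerate}
\end{lemma}

\begin{proof}
The integer $\sigma_r(\gamma)_i-\sigma_r(\gamma)_j$ lies at distance less than $1$ from $(\gamma_i-\gamma_j)/k$. It is therefore the floor or the ceiling of this number, which proves (2).

For $k$ integers with a given sum, the sum of the squares is minimal if and only if any two of them differ by at most $1$. Hence $(\sigma_r(\gamma))_r$ minimizes all the sums $\sum_r(a_i^{(r)}-a_j^{(r)})^2$ simultaneously, and every minimizer in (1) must do the same.

Let $(a^{(r)})_r$ be a minimizer. The pairs $(0,j)$ show that $a^{(r)}=\lfloor\gamma/k\rfloor+\mathbf 1_{S_r}$ for some $S_r\subset\{1,\dots,n\}$. If there were $i\in S_r\setminus S_{r'}$ and $j\in S_{r'}\setminus S_r$, the values of $a_i-a_j$ at $a^{(r)}$ and at $a^{(r')}$ would differ by $2$. So the sets $S_r$ are nested, and we may list them in increasing order. The number of sets containing a given $i$ is prescribed by $\gamma_i$, and this determines all of them.
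\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alcoved}]
Let $\Lambda=P\cap\ZZ^n$, $\Gamma=kP\cap\ZZ^n$ and $\mu(\gamma)=\sum_r\nu(\sigma_r(\gamma))$. For $c\in\CC^\Lambda$ and $\veps>0$, set
$$u_{c,\veps}=\sum_{a\in\Lambda}c_a\veps^{\nu(a)}z^a.$$
By Lemma \ref{lem:sorting},
\begin{equation}\label{eq:power}
u_{c,\veps}^k=\sum_{\gamma\in\Gamma}\veps^{\mu(\gamma)}Q_\gamma(c,\veps)z^\gamma,
\qquad Q_\gamma(c,0)=M_\gamma\prod_{r=0}^{k-1}c_{\sigma_r(\gamma)}.
\end{equation}
Here $Q_\gamma$ is a polynomial in $(c,\veps)$ and $M_\gamma$ is a positive integer, equal to $1$ if $\gamma\in k\ZZ^n$.

Let $\UU$ be the group of $k$-th roots of unity. We index the summands by the disjoint union $I=\UU^n\sqcup\{0,\dots,n\}$, which has $k^n+n+1$ elements. For $\mathbf c=(c^\iota)_{\iota\in I}\in(\CC^\Lambda)^I$ and $\veps\geq0$, define $\Phi_\veps(\mathbf c)\in\CC^\Gamma$ by
$$\Phi_\veps(\mathbf c)_\gamma=\sum_{\iota\in I}Q_\gamma(c^\iota,\veps).$$
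We look for a zero of $\Phi_0$ at which the differential is onto. Choose $\theta$ with $\theta^k=-k^n$, and let $\mathbf c^*$ be given, for $\omega\in\UU^n$ and $0\leq j\leq n$, by
$$c_a^\omega=\omega^a,\qquad
c_a^j=\begin{cases}\theta&\text{if }a_1+\cdots+a_n\equiv j\pmod{n+1},\\0&\text{otherwise.}\end{cases}$$
The first $k^n$ summands form an orbit of $\UU^n$, as in \cite{FOS}. The other $n+1$ are designed so that only their diagonal terms survive in the limit.

We first check that $\Phi_0(\mathbf c^*)=0$. The indices $\omega$ contribute $M_\gamma\sum_\omega\omega^\gamma$ to the coordinate $\gamma$. This is $k^n$ if $\gamma\in k\ZZ^n$, and $0$ otherwise. For the indices $j$ there are two cases.
\begin{itemize}
\item If $\gamma=ka$, then all the $\sigma_r(\gamma)$ equal $a$. Exactly one $j$ contributes, and its contribution is $\theta^k=-k^n$.
\item If $\gamma\notin k\ZZ^n$, then $\sigma_{k-1}(\gamma)-\sigma_0(\gamma)=\mathbf 1_S$ with $1\leq|S|\leq n$. The coordinate sums of these two vectors are distinct modulo $n+1$, so $Q_\gamma(c^j,0)=0$ for every $j$.
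\end{itemize}
In both cases the total is zero.

We next check that $d\Phi_0(\mathbf c^*)$ is onto. Fix $\beta\in\Gamma$ and let $a=\sigma_{k-1}(\beta)\in\Lambda$. Let $\mathbf h_\beta$ be the tangent vector whose entry of index $(\omega,a)$ is $\omega^{a-\beta}$ for each $\omega\in\UU^n$, and whose other entries vanish. If $m_\gamma(a)$ is the number of $r$ such that $\sigma_r(\gamma)=a$, then \eqref{eq:power} gives
$$\big(d\Phi_0(\mathbf c^*)\mathbf h_\beta\big)_\gamma=M_\gamma\,m_\gamma(a)\sum_{\omega\in\UU^n}\omega^{\gamma-\beta}.$$
This number is nonzero for $\gamma=\beta$. Conversely, if it is nonzero, then $\gamma=\beta+kt$ for some $t\in\ZZ^n$, and for some $r$
$$\sigma_{k-1}(\beta)=a=\sigma_r(\gamma)=\sigma_r(\beta)+t.$$
All the coordinates of $t$ are then nonnegative. Thus, if $\Gamma$ is listed by increasing sum of coordinates, the vectors $d\Phi_0(\mathbf c^*)\mathbf h_\beta$ form a triangular matrix with nonzero diagonal.

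Finally, let $F=\sum_{\gamma\in\Gamma}F_\gamma z^\gamma$ and fix an integer $L>\max_\Gamma\mu$. For $\xi\in\CC^\Gamma$, put
$$\Psi_\veps(\xi)=\Phi_\veps\Big(\mathbf c^*+\sum_{\beta\in\Gamma}\xi_\beta\mathbf h_\beta\Big)-\big(\veps^{L-\mu(\gamma)}F_\gamma\big)_{\gamma\in\Gamma}.$$
As $\veps\to0$, these maps converge locally uniformly to a map which vanishes at $0$ and has an invertible differential there. By Lemma \ref{lem:rouche}, $\Psi_\veps$ has a zero for some $\veps>0$. For the corresponding $\mathbf c$, formula \eqref{eq:power} reads
$$\sum_{\iota\in I}u_{c^\iota,\veps}^k=\veps^LF,$$
and we divide by $\veps^L$.
\end{proof}

\subsection{Applications to polynomials}

\begin{proof}[Proof of Theorem \ref{thm:several}]
The simplex $P=\{a;\ d\geq a_1\geq\cdots\geq a_n\geq0\}$ is alcoved. Setting $z_1=x_1$ and $z_i=x_i/x_{i-1}$ for $i\geq2$, we get
$$z^a=x_1^{a_1-a_2}\cdots x_{n-1}^{a_{n-1}-a_n}x_n^{a_n}.$$
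This identifies $\mathcal L(P)$ and $\mathcal L(kP)$ with the spaces of polynomials in $x$ of degree at most $d$ and at most $kd$. The upper bound follows from Theorem \ref{thm:alcoved}. The lower bound follows from \eqref{eq:count}, whose right-hand side tends to $k^n$ as $d\to\infty$, because $r_k(n,d)$ is an integer.
\end{proof}

\begin{example}
Boxes are alcoved as well. Hence a polynomial of degree at most $kd_i$ in each variable $x_i$, $1\leq i\leq n$, is a sum of $k^n+n+1$ $k$-th powers of polynomials of degree at most $d_i$ in each $x_i$.
\end{example}

\section{Truncated powers}\label{sec:truncated}

\subsection{A general estimate}

To bound $W(k)$, we first represent $x$ modulo $x^{ak}$ with few summands. An average over roots of unity, a device familiar from the examples in \cite{NS}, forces the error to be $x^{ak}$ times a polynomial in $x^s$. This error is then removed with about $k/2$ powers.

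\begin{theorem}\label{thm:general}
Let $a,b,s$ be positive integers such that
$$ak=bs+1\qquad\text{and}\qquad 2b\leq s<k.$$
Put $m=\lfloor s/2\rfloor$ and $e=\lfloor km/s\rfloor$. Then $x$ is a sum of $3s+k-e+1$ $k$-th powers of polynomials of degree at most $a+s$. In particular,
$$W(k)\leq\frac k2+3s+\frac k{2s}+2.$$
\end{theorem}

Two lemmas are needed; their proofs are given in Subsection \ref{sub:lemmas}. The first combines a differential computation in the manner of \cite{FOS} with the doubling argument of \cite{BT}. The second is a special case of Sylvester's theory of binary forms.

\begin{lemma}\label{lem:prescribe}
Let $0\leq n_1<\cdots<n_b\leq kb$ be integers and let $t\in\CC^b$. There exist polynomials $u_1,u_2$ of degree at most $b$ such that, for every $j$, the coefficient of $x^{n_j}$ in $u_1^k+u_2^k$ is $t_j$.
\end{lemma}

\begin{lemma}\label{lem:sylvester}
A polynomial $G\in\CC[y]$ of degree exactly $e$, with $0\leq e\leq k/2$, is a sum of $k-e+1$ $k$-th powers of polynomials of degree at most $1$.
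\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For $f\in\CC[x]$, let
$$\Pi f(x)=\frac1s\sum_{\omega^s=1}\omega^{-1}f(\omega x).$$
The operator $\Pi$ keeps the monomials whose exponent is congruent to $1$ modulo $s$ and deletes the others. Moreover, $\Pi(u^k)$ is a sum of $s$ $k$-th powers of polynomials of the same degree as $u$.

The exponents congruent to $1$ modulo $s$ and smaller than $ak=1+bs$ are $1,1+s,\dots,1+(b-1)s$. There are $b$ of them, and they do not exceed $kb$. By Lemma \ref{lem:prescribe}, there are $u_1,u_2$ of degree at most $b$ and a polynomial $G_0$ such that
$$\Pi\big(u_1^k+u_2^k\big)=x+x^{ak}G_0(x^s).$$
Since $b\leq m$, $a\geq1$ and $k>s$, we have
$$\deg(G_0)\leq\frac{k(b-a)}s<\frac{km}s-1<e.$$
Now let $u_3=x^a(1+x)^m$. As $ak\equiv1$ modulo $s$,
$$\Pi\big(u_3^k\big)=x^{ak}G_1(x^s),\qquad G_1(y)=\sum_{j=0}^e\binom{km}{js}y^j.$$
The polynomial $G=G_0+G_1$ has degree exactly $e$, and $e\leq k/2$. By Lemma \ref{lem:sylvester}, $G=\sum_{i=1}^{k-e+1}\ell_i^k$ with $\deg(\ell_i)\leq1$. We obtain
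$$x=\Pi\big(u_1^k\big)+\Pi\big(u_2^k\big)+\Pi\big(u_3^k\big)-\sum_{i=1}^{k-e+1}\big(x^a\ell_i(x^s)\big)^k,$$
which is the required representation. The last assertion follows from the inequality $e>k(s-1)/(2s)-1$.
\end{proof}

\begin{example}
Let $k=2b^2+1$, $s=2b$ and $a=1$. Then $e=b^2$, so that $W(2b^2+1)\leq b^2+6b+2$. For $b=7$, the polynomial $x$ is a sum of $93$ ninety-ninth powers of polynomials of degree at most $15$. Thus $xy^{99d-1}$ needs fewer than $99$ summands for every $d\geq15$.
\end{example}

\subsection{Proof of Theorem \ref{thm:free}}

We use the following standard consequence of the Weil--Estermann bound for Kloosterman sums (see \cite{Shp}). Let $I$ and $J$ be intervals of integers contained in $[1,k-1]$, and let $\varphi$ be Euler's function. For every $\veps>0$, the number of $(b,s)\in I\times J$ such that $bs\equiv-1$ modulo $k$ is
$$\frac{\varphi(k)}{k^2}|I||J|+O_\veps\big(k^{1/2+\veps}\big).$$

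We may assume that $\veps<1/4$ and that $k$ is large. Take $H=\lceil k^{3/4+\veps}\rceil$, $I=[1,H]$ and $J=[2H,3H]$, so that $3H<k$. Since $\varphi(k)\geq k^{1-\veps/2}$ for large $k$, the main term is at least $k^{1/2+3\veps/2}$ and exceeds the error term. Hence there are $b\in I$ and $s\in J$ such that $a=(bs+1)/k$ is a positive integer. Theorem \ref{thm:general} applies and gives
$$W(k)\leq\frac k2+9H+\frac k{4H}+2=\frac k2+O\big(k^{3/4+\veps}\big).$$
This is the announced estimate. \qed

\subsection{Proofs of Lemmas \ref{lem:prescribe} and \ref{lem:sylvester}}\label{sub:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:prescribe}]
Write $[x^n]f$ for the coefficient of $x^n$ in $f$. On the space of polynomials of degree at most $b$, consider the map
$$\pi(u)=\big([x^{n_j}]u^k\big)_{1\leq j\leq b}.$$
We claim that its differential at $(1+x)^b$ is onto. Let $L=\sum_j\lambda_j[x^{n_j}]$ be a linear form which vanishes on $(1+x)^{(k-1)b}h$ whenever $\deg(h)\leq b$. Set
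$$T(y)=L\big((1+yx)^{kb}\big)=\sum_{j=1}^b\lambda_j\binom{kb}{n_j}y^{n_j}.$$
For $0\leq r\leq b$, the number $T^{(r)}(1)$ is a multiple of $L\big(x^r(1+x)^{kb-r}\big)$, which is zero. Applying the powers of $y\,d/dy$ to $T$ and evaluating at $y=1$, we find
$$\sum_{j=1}^b\lambda_j\binom{kb}{n_j}n_j^r=0,\qquad 0\leq r\leq b-1.$$
This is a Vandermonde system, so all the $\lambda_j$ vanish and the claim is proved.

The polynomial map $\pi$ is therefore dominant. By Chevalley's theorem, its image contains a nonempty Zariski open set $\Omega\subset\CC^b$. The dense open sets $\Omega$ and $t-\Omega$ intersect, which gives $t=\pi(u_1)+\pi(u_2)$ for some $u_1,u_2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sylvester}]
Let $r=k-e+1$, so that $r\geq e+1$. Write $G(y)=\sum_{l=0}^k\binom kl g_ly^{k-l}$. Since $G$ has degree exactly $e$,
$$\sum_{l=0}^kg_lz^l=z^{k-e}g(z)\qquad\text{with }g(0)\neq0.$$
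Let $q_0$ be the Taylor polynomial of order $e$ of $1/g$ at $0$, and let $q=q_0+\kappa z^r$. We choose $\kappa\neq0$ such that $-\kappa$ is not a critical value of the nonconstant rational function $q_0/z^r$. Then $q$ has $r$ simple nonzero roots, which we denote by $1/\rho_1,\dots,1/\rho_r$. Partial fractions give complex numbers $\lambda_i$ such that
$$\frac{z^{k-e}}{q(z)}=\sum_{i=1}^r\frac{\lambda_i}{1-\rho_iz}.$$
Since $1/q\equiv g$ modulo $z^{e+1}$, the left-hand side is congruent to $\sum_lg_lz^l$ modulo $z^{k+1}$. Hence $g_l=\sum_i\lambda_i\rho_i^l$ for $0\leq l\leq k$, that is, $G(y)=\sum_{i=1}^r\lambda_i(y+\rho_i)^k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bay} F. Bayart, \emph{Hypercyclic algebras}, J. Funct. Anal. \textbf{276} (2019), 3441--3467; arXiv:1804.01730.

\bibitem{BT} G. Blekherman and Z. Teitler, \emph{On maximum, typical and generic ranks}, Math. Ann. \textbf{362} (2015), 1021--1031.

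\bibitem{Dr} J. Draisma, \emph{A tropical approach to secant dimensions}, J. Pure Appl. Algebra \textbf{212} (2008), 349--363.

\bibitem{FLOS} R. Fr\"oberg, S. Lundqvist, A. Oneto and B. Shapiro, \emph{Algebraic stories from one and from the other pockets}, Arnold Math. J. \textbf{4} (2018), 137--160.

\bibitem{FOS} R. Fr\"oberg, G. Ottaviani and B. Shapiro, \emph{On the Waring problem for polynomial rings}, Proc. Natl. Acad. Sci. USA \textbf{109} (2012), 5600--5602.

\bibitem{GH} G. G. Gundersen and W. K. Hayman, \emph{The strength of Cartan's version of Nevanlinna theory}, Bull. London Math. Soc. \textbf{36} (2004), 433--454.

\bibitem{HL} W. K. Hayman and E. F. Lingham, \emph{Research Problems in Function Theory}, fiftieth anniversary edition, Springer, 2019.

\bibitem{LORS} S. Lundqvist, A. Oneto, B. Reznick and B. Shapiro, \emph{On generic and maximal $k$-ranks of binary forms}, J. Pure Appl. Algebra \textbf{223} (2019), 2062--2079.

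\bibitem{Mil} J. Milnor, \emph{Singular Points of Complex Hypersurfaces}, Ann. of Math. Studies 61, Princeton University Press, 1968.

\bibitem{NS} D. J. Newman and M. Slater, \emph{Waring's problem for the ring of polynomials}, J. Number Theory \textbf{11} (1979), 477--487.

\bibitem{Shp} I. E. Shparlinski, \emph{Modular hyperbolas}, Japan. J. Math. \textbf{7} (2012), 235--294.

\bibitem{St} B. Sturmfels, \emph{Gr\"obner Bases and Convex Polytopes}, University Lecture Series 8, American Mathematical Society, 1996.

\end{thebibliography}

\end{document}
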